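\documentclass[letterpaper]{amsart}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\fr}{\mathfrak{r}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{assumption}[thm]{Assumption}

\title{Universality for Random Surface Local Statistics in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

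\begin{document}

\begin{abstract}
We consider random integer-valued height functions on $\Z^d$, for any $d \ge 2$, with bounded increments and an arbitrary convex pair interaction of finite range. Examples include the analogs of lozenge tilings in all dimensions, graph homomorphisms, and Lipschitz functions. We prove a local law valid on every domain and under all boundary data: if the surface is close to a plane of non-extremal slope on one cube, then it is close to a plane of the same slope on all smaller concentric cubes, down to a constant scale. Consequently, at every point where the limit shape has a non-extremal gradient $s$, the local statistics averaged over a window, which may grow arbitrarily slowly, are those of a translation-invariant Gibbs measure of slope $s$. This measure is unique if $s \notin \mathbb{Q}^d$. The averaging cannot in general be omitted, but we remove it whenever the height is delocalized. The proofs use neither exact solvability nor smoothness of the surface tension.
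\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Preface}

A random surface with prescribed boundary values can be examined on two very different scales. On the scale of its domain it concentrates around a \emph{limit shape}, which minimizes the integral of a surface tension $\sigma$. This was shown by Cohn-Kenyon-Propp \cite{CKP} for domino tilings, by Sheffield \cite{S} for convex nearest-neighbor interactions in any dimension, and by Lammers-Tassy \cite{LT} for a wide class of monotone models. On the scale of the lattice the surface remains random. Conjecture 13.5 of \cite{CKP} predicts, for tilings, that the first description determines the second. Near a point where the limit shape has gradient $s$, one should see the translation-invariant Gibbs measure of slope $s$, whatever the boundary data.

Aggarwal \cite{A} proved this for uniformly random lozenge tilings of general domains. The heart of that work is a \emph{local law}, which says that the slope of the surface does not drift as one descends from the macroscopic to the microscopic scale. Exact solvability enters there in three ways. The surface tension is explicit and smooth, so that the theory of \cite{DS} and elliptic estimates apply. Tilings of hexagons serve as barriers. Finally, the local limit is identified through the determinantal random walks studied by Gorin-Petrov \cite{GP}. For other dimer models, whose Gibbs measures were found in \cite{KOS}, local limits are known on special families of domains; see \cite{BBG} for a recent example.

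Most random surfaces are not solvable, and in dimensions $d \ge 3$ no integer-valued model is expected to have a comparable theory. The large deviation principles of \cite{S,LT} describe their local statistics only after averaging over a region of macroscopic size. Finer results exist for real-valued gradient models \cite{FS,AD,D}, but they rest on the Langevin dynamics and on the ellipticity of $\sigma$. For integer heights $\sigma$ can have corners, and it was only known to be strictly convex in a qualitative sense. To our knowledge, no local law under general boundary data was available for any integer-valued model in dimension $d \ge 3$.

In this paper we prove the local law for all translation-invariant convex pair interactions with finite range and bounded increments, in all dimensions (Theorem \ref{locallaw}). We deduce the prediction of \cite{CKP} for these models, for statistics averaged over any diverging window (Theorem \ref{main}). In this generality the window is necessary, as follows from recent work of Adhikari-Gheissari-Peled \cite{AGP}; see Remark \ref{sharp}.

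As in \cite{A}, and in the large-scale regularity theory of homogenization \cite{AS}, we iterate a \emph{scale reduction estimate}. Since no elliptic theory is available, that estimate must have a different source. It has three parts.

1. The free energy of a block extends to a convex function of real-valued boundary data. By Jensen's inequality, the mean height function in a cube is then a near-minimizer of a convex functional, with a power-law error. This replaces the effective global laws of \cite{A}.

2. We show that the convexity of $\sigma$ between two slopes at distance $b$ is at least $\exp(-C b^{-d})$. Strict convexity was proven in \cite{S,L,LT} by producing several infinite clusters and contradicting the Burton-Keane theorem. We keep Sheffield's cluster swapping, but combine it with a two-arm estimate adapted from percolation theory \cite{AKN,GGR}.

3. Suppose that, after subtracting a plane and rescaling, the surface is within $L^1$ distance $\delta$ of an $\eta$-Lipschitz function. We compare it with the solution of a penalized variational problem, which is exactly $\eta$-Lipschitz by the maximum principle. On a smaller cube this improves $\delta$ to $\delta^{1 + \gamma}$, while increasing $\eta$ by $C (\log \delta^{-1})^{-1/d}$. As in De Giorgi's method the gain is superlinear, and so these increments are summable, despite the weakness of the bound in the second part.

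Throughout, $|x|$ is the Euclidean norm, $Q_r = [-r, r]^d \cap \Z^d$, and $\osc_S g = \max_S g - \min_S g$. The constants $c, C > 0$ may change from line to line. They depend only on the model and on a compact set $\cK$ of slopes, when one has been fixed.

\subsection{Height Functions}

Fix integers $d \ge 2$ and $\fr \ge 1$. We regard $\Z^d$ as a graph in which $x \sim y$ if $0 < |x - y|_{\infty} \le \fr$. For $R \subset \Z^d$, let $\partial R$ denote the set of vertices outside of $R$ that are adjacent to it. For each $z \sim 0$ fix an integer $q_z$ and a convex function $V_z : \Z \to \R \cup \{ \infty \}$ that is finite exactly on $[-q_{-z}, q_z]$, with $V_{-z}(-k) = V_z(k)$. Set $q = \max_z |q_z|$. We assume that the set of \emph{non-extremal slopes}
\[
\cT = \{ s \in \R^d : s \cdot z < q_z \text{ for all } z \sim 0 \}
\]
is nonempty. A function $g : \Z^d \to \R$ is \emph{admissible} if $g(x + z) - g(x) \le q_z$ for all $x$ and all $z \sim 0$. A \emph{height function} is an admissible function with integer values.

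For a finite set $R$ and a height function $\xi$, define a measure on the height functions $h$ equal to $\xi$ outside of $R$ by
\[
\P_R^{\xi}[h] = \exp \Big( \cE_R(\xi) - \sum V_{y - x} \big( h(y) - h(x) \big) \Big).
\]
The sum is over the edges $\{ x, y \}$ meeting $R$, and the \emph{free energy} $\cE_R(\xi)$ makes the total mass $1$.

\begin{exa}
\label{examples}
Below, each $V_z$ that is not specified vanishes on a long interval, so that it has no effect. We write $\mathbf{e}_i$ for the coordinate vectors.
\begin{enumerate}
\item Let $V_z$ vanish on $\{ 0, 1 \}$, and be infinite elsewhere, for $z \in \{ \mathbf{e}_1, \ldots, \mathbf{e}_d, \mathbf{e}_1 + \cdots + \mathbf{e}_d \}$. This gives the uniformly random stepped surfaces in $\R^{d+1}$ of \cite{LMN,L}. They are lozenge tilings if $d = 2$, and rhombohedral tilings (such as boxed solid partitions) if $d = 3$.
\item If we impose this only for $z \in \{ \mathbf{e}_1, \ldots, \mathbf{e}_d \}$, then $2 h(x) - \sum_i x_i$ is a uniformly random graph homomorphism to $\Z$. For $d = 2$, adding interactions along the diagonals gives the six-vertex model with weights $\mathsf{c} \ge \max \{ \mathsf{a}, \mathsf{b} \}$.
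\item Taking $V_{\mathbf{e}_i}(k) = \beta |k|$ for $|k| \le m$ gives random $m$-Lipschitz functions, for any $\beta \ge 0$.
\end{enumerate}
\end{exa}

\subsection{Infinite-Volume Gibbs Measures}

In infinite volume we identify height functions that differ by a constant. They then form a compact space, on which $\Z^d$ acts by $\mathfrak{S}_x h = h(x + \cdot) - h(x)$. A random element $H$ of this space is \emph{Gibbs} if, for each finite $R$, its conditional law given that it equals $\xi$ outside of $R$ is $\P_R^{\xi}$.

\begin{definition}
For $s \in \cT$, let $\fG_s$ denote the set of translation-invariant Gibbs measures under which $H(x) - H(0) = s \cdot x + o(|x|)$ almost surely, as $|x|$ tends to $\infty$.
\end{definition}

The ergodic components of a translation-invariant Gibbs measure are Gibbs; see Chapter 14 of \cite{G} and Chapter 3 of \cite{S}. So $\fG_s$ consists of the mixtures of ergodic Gibbs measures that all have slope $s$.

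\subsection{Results}

We require only that a limit shape exist. This is supplied by the variational principles of \cite{S,LT} when the rescaled domains and boundary data converge in the sense of those works.

\begin{assumption}
\label{shape}
For each $N \ge 1$, let $H_N$ have law $\P_{R_N}^{\xi_N}$. Suppose there are an open set $\mathfrak{R} \subseteq \R^d$ and a function $\mathcal{H} : \mathfrak{R} \to \R$ with the following property. For each compact $\mathfrak{K} \subset \mathfrak{R}$, we have $N \mathfrak{K} \cap \Z^d \subseteq R_N$ for large $N$, and $\max_{x \in N \mathfrak{K} \cap \Z^d} | N^{-1} H_N(x) - \mathcal{H}(N^{-1} x) |$ tends to $0$ in probability.
\end{assumption}

\begin{thm}
\label{main}
Adopt Assumption \ref{shape}. Let $\mathfrak{v} \in \mathfrak{R}$ be any point at which $\mathcal{H}$ is differentiable, with $s = \nabla \mathcal{H}(\mathfrak{v}) \in \cT$. Let $v_N \in \Z^d$ and $r_N \in \Z_{\ge 0}$ satisfy $N^{-1} v_N \to \mathfrak{v}$ and $N^{-1} r_N \to 0$, and define the empirical measure
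\[
\mathsf{L}_N = |Q_{r_N}|^{-1} \sum_{x \in v_N + Q_{r_N}} \delta_{\mathfrak{S}_x H_N}.
\]
\begin{enumerate}
\item If $r_N \to \infty$, then every limit point of $\E[\mathsf{L}_N]$ lies in $\fG_s$.
\item If $\max_k \P[H_N(v_N) = k] \to 0$, then the same holds with $r_N = 0$, that is, for the law of $\mathfrak{S}_{v_N} H_N$ itself.
\item If $s \notin \mathbb{Q}^d$, then $\fG_s$ has a single element $\mu_s$. Whenever $\fG_s = \{ \mu_s \}$ and $r_N \to \infty$, we have $\mathsf{L}_N \to \mu_s$ in probability.
\end{enumerate}
\end{thm}

For nearest-neighbor interactions, the uniqueness in the third part is due to Sheffield (Corollary 8.7.6 of \cite{S}). If in addition $d = 2$, it holds for every $s \in \cT$, by Theorem 9.1.1 there. The new content of Theorem \ref{main} is that the slope seen in an arbitrarily small window, around any given vertex, is the macroscopic one.

\begin{rem}
\label{sharp}
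The condition $r_N \to \infty$ in the first part is sharp. Consider the third model in Example \ref{examples} with $d = 3$, $m = 1$, and $\beta$ large, and let $s = (0, 0, \theta) \in \cT$ with $\theta$ irrational. It is shown in \cite{AGP} that the extremal components of $\mu_s$ are indexed by an offset that is uniformly distributed on $[0, 1]$. If $\xi$ is a typical sample from one component, then $\P_{Q_N}^{\xi}$ converges to that component, and its limit shape is linear. For $v_N = 0$ and constant $r_N$, the limit of $\E[\mathsf{L}_N]$ involves finitely many offsets, and so it is singular with respect to $\mu_s$.
\end{rem}

\begin{rem}
We do not classify the unaveraged limits when the height is localized, nor decide when it is localized. In particular, to recover the unaveraged theorem of \cite{A} from the second part, one needs delocalization as an input. Models with unbounded increments are not treated here.
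\end{rem}

\subsection{Outline}

Section \ref{Prelim} collects preliminaries. In Section \ref{Convergence} we state the local law and deduce Theorem \ref{main} from it. In Section \ref{Reduction} we prove the scale reduction estimate, assuming the effective strict convexity of $\sigma$, and in Section \ref{LocalProof} we iterate it to obtain the local law. Strict convexity is established in Section \ref{Convexity}. Appendix \ref{Unique} extends Sheffield's uniqueness theorem to interactions of finite range.

\section{Miscellaneous Preliminaries}
\label{Prelim}

\subsection{Monotonicity and Concentration}

Since the $V_z$ are convex, replacing a pair $(h, h')$ by $(h \vee h', h \wedge h')$ does not increase the total energy of any edge. By Holley's inequality \cite{H}, $\P_R^{\xi}$ is therefore stochastically increasing in $\xi$. By the four functions theorem \cite{AhD},
\begin{equation}
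\label{submodular}
\cE_R(\xi \vee \xi') + \cE_R(\xi \wedge \xi') \le \cE_R(\xi) + \cE_R(\xi').
\end{equation}
The next lemma is the martingale argument of \cite{CEP}.

\begin{lem}
\label{concentration}
\begin{enumerate}
\item Under any $\P_{Q_r}^{\xi}$, we have $\P \big[ \max |H - \E[H]| > r^{2/3} \big] \le C r^d \exp(-c r^{1/3})$.
\item For each $p \in \cT$ there is a measure in $\fG_p$ under which $\P \big[ |H(x) - H(0) - p \cdot x| > t \big] \le 2 \exp(-c t^2 / |x|)$, for all $x \ne 0$ and $t > 0$.
\end{enumerate}
\end{lem}

\begin{proof}
Reveal $H$ along a shortest path from $\partial Q_r$ to a vertex $x$. At each step, the possible values at the new vertex differ by at most $2q$. By monotonicity and invariance under adding constants, so do the resulting conditional means of $H(x)$. The Azuma-Hoeffding inequality and a union bound give the first part.

For the second, take $p_L \in L^{-1} \Z^d$ tending to $p$. Consider the model on the torus, that is, on height functions such that $h(0) = 0$ and $h(x) - p_L \cdot x$ is $L \Z^d$-periodic. Its increments are translation-invariant, so $\E[H(x)] = p_L \cdot x$. The same argument along a path from $0$ to $x$ gives the bound. Any limit point is Gibbs and satisfies it, and so lies in $\fG_p$ by the Borel-Cantelli lemma.
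\end{proof}

\subsection{Convexity of the Free Energy}

If $g$ is admissible, then $\lfloor g + \theta \rfloor$ is a height function for each $\theta \in \R$. So we may extend the free energy to admissible functions by setting
\begin{equation}
\label{extension}
\cE_R(g) = \int_0^1 \cE_R \big( \lfloor g + \theta \rfloor \big) d \theta.
\end{equation}
This extension is continuous, satisfies \eqref{submodular}, and is unchanged when a real constant is added to $g$. The following is a standard fact on $L$-convex functions; see Section 7.7 of \cite{M}.

\begin{lem}
The function $\cE_R$ is convex on the set of admissible functions.
\end{lem}

\begin{proof}
View $\cE_R$ as a function on $\Z^{\partial R}$, equal to $\infty$ at points that do not extend to height functions. It is submodular by \eqref{submodular}. On each unit cube with integer vertices, \eqref{extension} is its Lov\'{a}sz extension, which is convex \cite{Lo}. Every point lies in the interior of such a cube after a suitable constant is added. So $\cE_R$ is locally convex on a convex set, and hence convex.
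\end{proof}

Given an integer $\ell \ge 1$, let $B = \{ 1, \ldots, \ell \}^d$ and define the \emph{block energy}
\[
e_x(g) = \ell^{-d} \cE_{x + B}(g).
\]
It is convex and submodular, depends only on the restriction of $g$ to $x + Q_{\ell + \fr}$, and satisfies $|e_x| \le C$. We say that $g$ has \emph{slack} $\lambda > 0$ if $g(x + z) - g(x) \le q_z - \lambda$ for all $x$ and $z \sim 0$.

\begin{lem}
\label{lipschitz}
Let $g$ have slack $\lambda$, and let $g'$ be admissible. If $g' - g$ is $\beta$-Lipschitz on $x + Q_{\ell + \fr}$, then $|e_x(g') - e_x(g)| \le C \beta / \lambda$.
\end{lem}

\begin{proof}
Extend $g' - g$ from that cube to a $\beta$-Lipschitz function $\phi$ on $\Z^d$, and set $\theta = \beta \fr \sqrt{d} / \lambda$. We may assume that $0 < \theta < 1$. The functions $g \pm \theta^{-1} \phi$ are admissible, so convexity and boundedness give $e_x(g \pm \phi) \le e_x(g) + C \theta$. Also, $e_x(g + \phi) + e_x(g - \phi) \ge 2 e_x(g)$.
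\end{proof}

The next lemma says that the mean height function nearly minimizes the total block energy.

\begin{lem}
\label{blocks}
Let $Q$ be a cube of side length $L \ge \ell$, let $u = \E_Q^{\xi}[H]$, and let $g$ be admissible and equal to $\xi$ outside of $Q$. Setting $\varsigma = L^d (\ell^{-1} + \ell L^{-1})$, we have
\[
\sum_{x \in Q} e_x(u) - C \varsigma \le \cE_Q(\xi) \le \sum_{x \in Q} e_x(g) + C \varsigma.
\]
\end{lem}

\begin{proof}
Fix a coset of $(\ell + \fr) \Z^d$, and let $X$ be the set of its elements $x$ with $x + B \subseteq Q$. No edge joins two of these blocks. The rest $W$ of $Q$ satisfies $|W| \le C \varsigma$. Since $W \cup Q^c$ is connected, $H|_W$ takes at most $e^{C \varsigma}$ values. Summing over the heights in the blocks shows, for each possible $h$, that
\[
\cE_Q(\xi) = \sum_{x \in X} \cE_{x + B}(h) + \log \P_Q^{\xi} \big[ H|_W = h|_W \big] + O(\varsigma).
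\]
For the upper bound, take $h = \lfloor g + \theta \rfloor$, discard the logarithm, and integrate over $\theta \in [0, 1)$. For the lower bound, average over $h$ under $\P_Q^{\xi}$, bound the entropy of $H|_W$ by $C \varsigma$, and apply Jensen's inequality. In both cases we conclude by averaging over the coset.
\end{proof}

For $p \in \cT$, let $\sigma_{\ell}(p)$ be the block energy of the linear function $x \mapsto p \cdot x$.

\begin{lem}
\label{tension}
The surface tension $\sigma = \lim_{\ell \to \infty} \sigma_{\ell}$ exists on $\cT$, is convex, and satisfies $|\sigma - \sigma_{\ell}| \le C / \ell$. If $p \in \cT$ and $\xi_L$ are height functions with $\osc_{\partial Q_L} (\xi_L(x) - p \cdot x) = o(L)$, then $|Q_L|^{-1} \cE_{Q_L}(\xi_L) \to \sigma(p)$.
\end{lem}

\begin{proof}
It suffices to show that every limit point of $|Q_L|^{-1} \cE_{Q_L}(\xi_L)$ is within $C / \ell$ of $\sigma_{\ell}(p)$, for each $\ell$. After adding constants, we may assume that $\xi_L(x) = p \cdot x + o(L)$ on $\partial Q_L$.

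Let $u$ be the mean height function, and set $g_L = |Q_L|^{-1} \sum_{x \in Q_L} u(x + \cdot)$. By telescoping, the increments of $g_L$ converge pointwise to those of $p \cdot x$. By convexity and Lemma \ref{lipschitz}, $|Q_L|^{-1} \sum_{x \in Q_L} e_x(u) \ge e_0(g_L) \to \sigma_{\ell}(p)$. So Lemma \ref{blocks} gives the lower bound.

Next fix $\varepsilon > 0$, and $\rho > 0$ so small that $P^{\pm}(x) = p \cdot x \pm \rho \dist(x, Q_{(1 - \varepsilon) L})$ are admissible. The pointwise median of $P^-$, $\xi_L$, and $P^+$ is admissible, is linear on $Q_{(1 - \varepsilon) L}$, and equals $\xi_L$ on $\partial Q_L$ for large $L$. Using it in Lemma \ref{blocks} and letting $\varepsilon$ tend to $0$ gives the upper bound.
\end{proof}

\subsection{Cluster Swapping}
\label{Swapping}

We recall a form of the construction in Chapter 8 of \cite{S}. Describe a pair $(h, h')$ of height functions through $\zeta = h + h'$ and $f = h - h'$. For an edge $e = \{ x, x + z \}$, write $\nabla_e$ for the increment along it. For $j \ge 0$ with the parity of $\nabla_e \zeta$, set
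\[
W_e(j) = \exp \Big( - V_z \Big( \frac{\nabla_e \zeta + j}{2} \Big) - V_z \Big( \frac{\nabla_e \zeta - j}{2} \Big) \Big).
\]
This is nonincreasing in $j$ and vanishes for $j > 2q$. Given the pair, attach to the edges independent \emph{marks} $m_e \ge |\nabla_e f|$ of this parity, with $\P[m_e \ge j] = W_e(j) / W_e(|\nabla_e f|)$ for $j \ge |\nabla_e f|$. Under $\P_R^{\xi} \otimes \P_R^{\xi'}$, the probability of a marked pair is then
\begin{equation}
\label{weight}
e^{\cE_R(\xi) + \cE_R(\xi')} \prod_{e \cap R \ne \emptyset} \big( W_e(m_e) - W_e(m_e + 2) \big) \mathbf{1}_{|\nabla_e f| \le m_e}.
\end{equation}
The product depends on $f$ only through the indicators.

For $k \in \Z$, call $e = \{ x, y \}$ \emph{$k$-open} if $|f(x) - k| + |f(y) - k| > m_e$, and \emph{$k$-closed} otherwise. A \emph{$k$-cluster} is a connected component of the $k$-open edges. We will use the following three facts without comment.
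\begin{itemize}
\item At the two ends of a $k$-open edge, $f - k$ is nonzero and has the same sign.
\item If $|f(x) - k| > 2q$, then every edge at $x$ is $k$-open.
\item To \emph{reflect} a union $S$ of $k$-clusters is to replace $f$ by $2k - f$ on $S$, keeping $\zeta$ and the marks. This replaces $(h, h')$ by $(h' + k, h - k)$ on $S$. It preserves the constraints $|\nabla_e f| \le m_e$ and the set of $k$-open edges. If $S \subseteq R$, it preserves \eqref{weight}.
\end{itemize}

\section{Convergence of Local Statistics}
\label{Convergence}

In this section we establish Theorem \ref{main}, assuming two results that will be proven later.

\subsection{The Local Law}

We measure the distance from $h$ to a plane of slope $s$, on scale $r$ around $v$, by
\[
\Theta_r(h; v, s) = r^{-1} \max_{x \in Q_r} \big| h(v + x) - h(v) - s \cdot x \big|.
\]
The following theorem is proven in Section \ref{LocalProof}. Nothing is assumed in it about the domain or the boundary data.

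\begin{thm}
\label{locallaw}
For each compact $\cK \subset \cT$ there is a constant $C$ such that the following holds. Let $H$ have law $\P_R^{\xi}$, let $2 \le r_0 \le n$ be integers, and suppose that $v + Q_n \subseteq R$. With probability at least $1 - C \exp(-r_0^{1/4})$, for all $s \in \cK$ and $\varepsilon \in (0, \frac{1}{2})$ such that $\Theta_n(H; v, s) \le \varepsilon$, we have
\[
\Theta_r(H; v, s) \le C (\log \varepsilon^{-1})^{-1/d} + C (\log r)^{-1/d}, \qquad \text{for every integer } r \in [r_0, n].
\]
\end{thm}

The second result is proven in Appendix \ref{Unique}.

\begin{prop}
\label{uniqueness}
If $s \in \cT \setminus \mathbb{Q}^d$, then $\fG_s$ has exactly one element.
\end{prop}

\subsection{Proof of Theorem \ref{main}}

We first show that delocalization forces translation invariance.

\begin{lem}
\label{invariance}
Let $H$ have law $\P_R^{\xi}$, let $v, z \in \Z^d$, and let $\mathcal{O}$ be an event determined by the increments in $Q_n$. For a constant $C(n, z)$, we have
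\[
\big| \P[\mathfrak{S}_v H \in \mathcal{O}] - \P[\mathfrak{S}_{v + z} H \in \mathcal{O}] \big| \le C(n, z) \max_j \P[H(v) = j].
\]
\end{lem}

\begin{proof}
Let $H'$ be an independent copy of $H$, and mark the pair $h = H$, $h' = H'(\cdot + z)$. Condition on it outside of $R' = R \cap (R - z)$; its law is then of the form \eqref{weight}. If $x \notin R'$, then $H$ and $H'$ agree at $x$ or at $x + z$. So $|f| \le k$ outside of $R'$, where $k = q |z|_{\infty}$. Set $T = k + 2q(n + 2)$.

If $f(v) \ge k + T$, then the $k$-cluster of $v$ contains $v + Q_n$ and lies in $R'$. Reflect it. If $f(v) \le -k - T$, reflect the $(-k)$-cluster of $v$ instead. The new value of $f(v)$ is negative in the first case and positive in the second, so this map is injective. It preserves probabilities, and exchanges the increments of $h$ and $h'$ in $v + Q_n$. Hence the difference in question is at most $\P[|f(v)| < k + T]$. By independence, this is at most $2(k + T) \max_j \P[H(v) = j]$.
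\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mu$ be a limit point of $\E[\mathsf{L}_N]$. It is Gibbs, since the interaction has finite range. It is translation-invariant, by the averaging in the first part and by Lemma \ref{invariance} in the second.

Fix $\varepsilon \in (0, \frac{1}{2})$. By differentiability there is a small $\varrho > 0$ such that $|\mathcal{H}(\mathfrak{v} + y) - \mathcal{H}(\mathfrak{v}) - s \cdot y| \le \varepsilon \varrho / 4$ whenever $|y|_{\infty} \le 2 \varrho$. By Assumption \ref{shape}, with probability tending to $1$ we have $\Theta_{\lfloor \varrho N \rfloor}(H_N; x, s) \le \varepsilon$ for all $x \in v_N + Q_{r_N}$. Apply Theorem \ref{locallaw} at each such $x$, with $r_0 = r$ fixed, and average over $x$. Letting $N$ tend to $\infty$, and then $\varepsilon$ to $0$, gives
\[
\mu \big[ \Theta_r(H; 0, s) > C (\log r)^{-1/d} \big] \le C \exp(-r^{1/4}).
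\]
Thus $\mu \in \fG_s$ by the Borel-Cantelli lemma, which proves the first two parts.

The uniqueness in the third part is Proposition \ref{uniqueness}. If $\fG_s = \{ \mu_s \}$, then $\mu_s$ is ergodic. If also $r_N \to \infty$, any limit in law of $\mathsf{L}_N$ is a random translation-invariant measure with mean $\mu_s$, and so it equals $\mu_s$.
\end{proof}

\section{A Scale Reduction Estimate}
\label{Reduction}

\subsection{Statement of the Estimate}

We will use the following property of $\sigma$, which is proven in Section \ref{Convexity}.

\begin{thm}
\label{modulus}
For each compact, convex $\cK \subset \cT$ there is a constant $C$ such that, for all distinct $p, p' \in \cK$,
\[
\sigma(p) + \sigma(p') - 2 \sigma \Big( \frac{p + p'}{2} \Big) \ge \exp \big( - C |p - p'|^{-d} \big).
\]
\end{thm}

Fix a compact, convex $\cK \subset \cT$, and $\rho \in (0, 1)$ such that the closed $\rho$-neighborhood of $\cK$ lies in $\cT$. Fix also $s \in \cK$. Call $g : \Z^d \to \R$ \emph{$\eta$-regular} if $g(x) - s \cdot x$ is $\eta$-Lipschitz. If $\eta \le \rho$, then such a function is admissible, and if $\eta \le \rho / 2$, then it has slack $\rho / 2$. For a given height function $h$, define
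\[
\mathcal{D}_r(\eta) = \min_g \; r^{-d-1} \sum_{x \in Q_r} |h(x) - g(x)|,
\]
where $g$ ranges over the $\eta$-regular functions. Since admissible functions are uniformly Lipschitz, for any two of them $g, g'$ and any $\delta \le 1$ we have that
\begin{equation}
\label{sup}
\sum_{Q_r} |g - g'| \le \delta r^{d+1} \quad \text{implies} \quad \max_{Q_r} |g - g'| \le C \delta^{1/(d+1)} r.
\end{equation}

\begin{prop}
\label{reduction}
Set $\gamma = (10 d^2)^{-1}$. There is a constant $C$ such that the following holds. Let $h$ be a height function and $r \ge 1$ an integer such that $u = \E_{Q_r}^h[H]$ satisfies
\begin{equation}
\label{typical}
\max |h - u| \le r^{2/3}.
\end{equation}
Suppose that $\eta \le \rho / (100 \sqrt{d})$, that $r^{-1/5} \le \delta \le C^{-1}$, and that $\mathcal{D}_r(\eta) \le \delta$. Then, with $a = \lfloor \delta^{\gamma} r \rfloor$,
\[
\mathcal{D}_a \big( \eta + C (\log \delta^{-1})^{-1/d} \big) \le \delta^{1 + \gamma}.
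\]
\end{prop}

For the remainder of this section we adopt these assumptions. Set
\[
\ell = \lfloor r^{1/4} \rfloor, \qquad t = r^{1/2}, \qquad \kappa = A / a.
\]
Here $A$ is a large constant, to be fixed in the proof of Lemma \ref{caccioppoli}. Until then, constants denoted by $C$ or $C_0$ do not depend on $A$. We take $\delta$ to be small in terms of $A$.

Let $g_0$ attain $\mathcal{D}_r(\eta)$. By reflecting $g_0(x) - s \cdot x$ through the faces of $Q_r$, we may assume that this difference is $4r \Z^d$-periodic. By \eqref{typical} and \eqref{sup}, and since $\gamma < 1 / (d + 1)$,
\begin{equation}
\label{ug0}
\sum_{Q_r} |u - g_0| \le 2 \delta r^{d+1}; \qquad \max_{Q_r} |u - g_0| \le a / A.
\end{equation}

\subsection{A Penalized Variational Problem}

On the admissible functions $g$ such that $g(x) - s \cdot x$ is $4r \Z^d$-periodic, define
\[
\mathcal{J}(g) = \sum_{x \in \Z^d / 4r \Z^d} \big( e_x(g) + \kappa |g(x) - g_0(x)| \big).
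\]
The minimizers of $\mathcal{J}$ form a nonempty compact set. It is closed under pointwise maxima by submodularity, so it has a greatest element $v$.

\begin{lem}
\label{penalized}
The function $v$ is $\eta$-regular, and $\max |v - g_0| \le C a / A$.
\end{lem}

\begin{proof}
Let $\mathcal{J}'$ and $v'$ be obtained by replacing $g_0$ with some $g_0' \ge g_0$. Submodularity of the block energy and convexity of the absolute value give $\mathcal{J}(v \wedge v') + \mathcal{J}'(v \vee v') \le \mathcal{J}(v) + \mathcal{J}'(v')$. So $v \vee v'$ minimizes $\mathcal{J}'$, and therefore $v \le v'$. Apply this with $g_0' = g_0(\cdot + z) - s \cdot z + \eta |z|$, for which $v' = v(\cdot + z) - s \cdot z + \eta |z|$. As $z \in \Z^d$ is arbitrary, $v$ is $\eta$-regular.

Next suppose that $T = v(x_0) - g_0(x_0) \ge \ell$, for some $x_0$. Let $g = v \wedge \big( g_0 + \frac{\rho}{2} \dist(\cdot, x_0) \big)$, with the distance taken on the torus. This function is admissible and satisfies $|g - g_0| \le |v - g_0|$. Since $v - g_0$ is $2 \eta$-Lipschitz, $g = v$ outside of the ball of radius $4T / \rho$ around $x_0$. On the ball of radius $T / 2$, we have $|g - g_0| \le |v - g_0| - T / 2$. The block energies of $g$ and $v$ differ only within distance $CT$ of $x_0$, and the balls of radii $CT$ and $T / 2$ have comparable volumes. So $\mathcal{J}(v) \le \mathcal{J}(g)$ implies that $\kappa T \le C$. The lower bound on $v - g_0$ is symmetric, and $\ell \le a / A$.
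\end{proof}

For admissible $g$, define $\overline{g} : \R^d \to \R$ by extending $g$ to be constant on the unit cubes centered at lattice points, and then convolving with a standard mollifier supported in the ball of radius $t$. Then
\begin{equation}
\label{mollify}
|\overline{g} - g| \le C t \text{ on } \Z^d; \qquad |\nabla \overline{g}| \le C; \qquad |\nabla^2 \overline{g}| \le C / t; \qquad |\nabla \overline{v} - s| \le \eta + C / t.
\end{equation}
The last bound holds because the piecewise constant extension of $v$, minus $s \cdot x$, is within $C$ of an $\eta$-Lipschitz function on $\R^d$. On $\Z^d$ the function $\overline{g}$ is a convex combination of translates of $g$. So it is admissible and has at least the slack of $g$. In particular $w = (\overline{u} + \overline{v}) / 2$ has slack $\rho / 4$.

We now compare both $u$ and $v$ to $w$. A compactly supported cutoff could violate the constraints at edges where $u$ has no slack, so we use the weight
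\[
\chi(x) = \exp \big( - a^{-1} \min \{ |x|, r / 4 \} \big).
\]
Let $\chi_0 = e^{-r / 4a}$ denote its minimum, and set $S = \{ x \in \Z^d : |x| \le r / 3 \}$.

\begin{lem}
\label{caccioppoli}
For a suitable constant $A$, we have $\sum_{x \in S} \chi(x) \big( e_x(u) + e_x(v) - 2 e_x(w) \big) \le C \delta^{1 - \gamma} r^d$.
\end{lem}

\begin{proof}
Let $g$ be either $u$ or $v$. Set $P^{\pm}(x) = g_0(0) + s \cdot x \pm \rho \big( \frac{3r}{4} - |x| \big)$. Let $\widehat{w}$ equal the median of $g \wedge P^-$, $w$, and $g \vee P^+$ on $Q_r$, and equal $g$ elsewhere. By \eqref{ug0} and Lemma \ref{penalized}, both $g$ and $w$ are within $\rho r / 20$ of $g_0(0) + s \cdot x$ on $Q_r$. Hence $\widehat{w} = w$ for $|x| \le r / 2$, and $\widehat{w} = g$ for $|x| \ge 7r / 8$. In particular, $\widehat{w}$ is admissible. Define
\[
G = g + \chi (\widehat{w} - g).
\]

Let us check that $G$ is admissible. This is clear along edges on which $\chi$ is constant. Along any other edge $e = \{ x, y \}$, we have $\widehat{w} = w$ and
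\[
\nabla_e G = \big( 1 - \chi(x) \big) \nabla_e g + \chi(x) \nabla_e w + \big( \chi(y) - \chi(x) \big) \big( w(y) - g(y) \big).
\]
Since $|\chi(y) - \chi(x)| \le C \chi(x) / a$ and $|w - g| \le C a / A$, the last term is at most $C \chi(x) / A$ in absolute value. For large $A$, it is absorbed by the slack of $w$.

Next fix $x \in S$. On $x + Q_{\ell + \fr}$ we may write
\[
G = \big( 1 - \chi(x) \big) g + \chi(x) (w + \phi), \qquad \text{where} \quad \phi = \big( \chi / \chi(x) - 1 \big) (w - g).
\]
The Lipschitz constant of $\phi$ there is at most $C a^{-1} (|u(x) - v(x)| + t) \le C / A$. Extend $\phi$ to $\Z^d$ with the same constant, so that $w + \phi$ is admissible. Convexity and Lemma \ref{lipschitz} yield
\begin{equation}
\label{inner}
e_x(G) - e_x(g) \le \chi(x) \Big( e_x(w) - e_x(g) + C_0 a^{-1} \big( |u(x) - v(x)| + t \big) \Big).
\end{equation}
If $x \notin S$, then $\chi = \chi_0$ on $x + Q_{\ell + \fr}$, so convexity gives $e_x(G) - e_x(g) \le C \chi_0$.

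Now fix $A \ge 4 C_0$, large enough for the above. Each of $r^{-1/4}$, $t / a$, and $\chi_0 r / a$ is at most $\delta$. For $g = u$, Lemma \ref{blocks} and \eqref{inner} therefore give
\[
\sum_{x \in S} \chi(x) \big( e_x(u) - e_x(w) \big) \le \frac{\kappa}{4} \sum_S \chi |u - v| + C \delta r^d.
\]
For $g = v$, extend $G - v$ periodically and use that $\mathcal{J}(v) \le \mathcal{J}(G)$. On $S$ we have $|G - g_0| - |v - g_0| \le \frac{\chi}{2} \big( |u - g_0| - |v - g_0| \big) + Ct$, and on the rest of the torus $|G - v| \le C \chi_0 r$. Thus,
\[
\sum_{x \in S} \chi(x) \big( e_x(v) - e_x(w) \big) \le \frac{\kappa}{4} \sum_S \chi |u - v| + \frac{\kappa}{2} \sum_S \chi \big( |u - g_0| - |v - g_0| \big) + C \delta r^d.
\]
Add these bounds and use $|u - v| \le |u - g_0| + |v - g_0|$. The terms involving $|v - g_0|$ cancel, which leaves $\kappa \sum_S |u - g_0| + C \delta r^d$. We conclude by \eqref{ug0}.
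\end{proof}

\subsection{Proof of Proposition \ref{reduction}}

We first convert Lemma \ref{caccioppoli} into a bound on gradients, and then apply a Lipschitz truncation in the manner of \cite{AF}.

\begin{proof}[Proof of Proposition \ref{reduction}]
By Jensen's inequality, $e_x(\overline{u})$ is at most an average of the $e_y(u)$ over $|y - x| \le Ct$. Since $\chi$ is $a^{-1}$-Lipschitz, $\sum_S \chi(x) e_x(\overline{u}) \le \sum_S \chi(x) e_x(u) + C r^d t / a$. The same holds for $v$.

Set $w_{\pm} = w \pm (\overline{u} - \overline{v}) / 4$. By convexity, $e_x(w_+) + e_x(w_-) \le e_x(\overline{u}) + e_x(\overline{v})$. Each $g \in \{ w_+, w_-, w \}$ has slack $\rho / 8$, so by \eqref{mollify} its gradient lies in a fixed compact, convex subset of $\cT$. Lemmas \ref{lipschitz} and \ref{tension} then give $|e_x(g) - \sigma(\nabla g(x))| \le C (\ell / t + 1 / \ell) \le C \delta$. Inserting these bounds and Theorem \ref{modulus} into Lemma \ref{caccioppoli}, we obtain
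\begin{equation}
\label{gradient}
\sum_{x \in S} \chi(x) \exp \big( - C_1 |\nabla \overline{u}(x) - \nabla \overline{v}(x)|^{-d} \big) \le C \delta^{1 - \gamma} r^d,
\end{equation}
for some constant $C_1$. Define $\varpi$ by $\exp(-C_1 \varpi^{-d}) = \delta^{\gamma}$, so that $\varpi = C (\log \delta^{-1})^{-1/d}$. Let
\[
U(y) = \overline{u}(y) - s \cdot y; \qquad X = \big\{ y \in [-2a, 2a]^d : |\nabla U(y)| > \eta + 2 \varpi \big\}.
\]
By \eqref{mollify}, we have $|\nabla \overline{u} - \nabla \overline{v}| \ge \varpi$ at the lattice point nearest to any $y \in X$, and $\chi \ge c$ there. So \eqref{gradient} bounds the Lebesgue measure of $X$ by $C \delta^{1 - 2 \gamma} r^d \le C \delta^{1 - (d + 2) \gamma} a^d$.

Let $Y$ be the set of $y \in [-a, a]^d$ such that $X$ occupies a fraction at most $\varpi^{d+1}$ of every ball centered at $y$. By the Hardy-Littlewood maximal inequality, $[-a, a]^d \setminus Y$ has measure at most $\nu a^d$, where $\nu = \delta^{1 - (d + 3) \gamma}$.

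We claim that $U$ is $(\eta + C \varpi)$-Lipschitz on $Y$. Let $y, y' \in Y$ be at distance $D$, and consider the balls of radius $\varpi D$ centered on the segment between them. Each lies in $[-2a, 2a]^d$ and in the ball of radius $2D$ around $y$, so $X$ occupies a fraction at most $2^d \varpi$ of it. The average of $|\nabla U|$ over each is thus at most $\eta + C \varpi$. The averages of $U$ over the first and last of these balls are within $C \varpi D$ of $U(y)$ and $U(y')$. Integrating along the segment proves the claim.

Extend $U|_Y$ to a function $\widetilde{U}$ on $\R^d$ with the same Lipschitz constant. Every point of $[-a, a]^d$ is within $C \nu^{1/d} a$ of $Y$, and so
\[
\int_{[-a, a]^d} |U - \widetilde{U}| \le C \nu^{1 + 1/d} a^{d+1} \le C \delta^{1 + 2 \gamma} a^{d+1},
\]
by our choice of $\gamma$. Passing from this integral to a sum, and from $\overline{u}$ to $h$, costs at most $C r^{2/3} a^d$. Using $\widetilde{U}(x) + s \cdot x$ in the definition of $\mathcal{D}_a$, we find
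\[
\mathcal{D}_a(\eta + C \varpi) \le C \delta^{1 + 2 \gamma} + C r^{2/3} a^{-1} \le C \delta^{1 + 2 \gamma} + C \delta^{5/3 - \gamma} \le \delta^{1 + \gamma}. \qedhere
\]
\end{proof}

\section{Proof of the Local Law}
\label{LocalProof}

\begin{proof}[Proof of Theorem \ref{locallaw}]
We may assume that $v = 0$ and that $\cK$ is convex. By the Gibbs property, Lemma \ref{concentration}, and a union bound, with probability at least $1 - C \exp(-r_0^{1/4})$ the function $h = H$ satisfies \eqref{typical} on every integer scale in $[r_0, n]$. Restrict to this event, and fix $s$, $\varepsilon$, and $r$ as in the theorem. Since $\Theta_r \le C$ always holds, we may assume that $\varepsilon$ is small and $r$ is large.

Set $n_0 = n$, $\eta_0 = 0$, and $\delta_0 = \max \{ 3^d \varepsilon, n^{-1/5} \}$, so that $\mathcal{D}_{n_0}(\eta_0) \le \delta_0$. With $C$ as in Proposition \ref{reduction}, define
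\[
n_{j+1} = \lfloor \delta_j^{\gamma} n_j \rfloor; \qquad \delta_{j+1} = \max \big\{ \delta_j^{1 + \gamma}, n_{j+1}^{-1/5} \big\}; \qquad \eta_{j+1} = \eta_j + C (\log \delta_j^{-1})^{-1/d}.
\]
Let $k$ be the index with $n_{k+1} < r \le n_k$.

The sequence has two phases. As long as $\delta_j > n_j^{-1/5}$, we have $\log \delta_j^{-1} = (1 + \gamma)^j \log (3^d \varepsilon)^{-1}$. Once $\delta_j = n_j^{-1/5}$, this equality persists, and $\log n_{j+1} \le (1 - \gamma / 5) \log n_j$. Summing a geometric series in each phase gives
\begin{equation}
\label{sum}
\sum_{j = 0}^k (\log \delta_j^{-1})^{-1/d} \le C (\log \varepsilon^{-1})^{-1/d} + C (\log r)^{-1/d}.
\end{equation}
In particular, $\eta_j$ and $\delta_j$ are small for all $j \le k$. So Proposition \ref{reduction} applies at each step and yields $\mathcal{D}_{n_k}(\eta_k) \le \delta_k$. By \eqref{sup} and the bound $r \ge \delta_k^{\gamma} n_k$, it follows that
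\[
\Theta_r(H; 0, s) \le \sqrt{d} \, \eta_k + C \delta_k^{1/(d+1) - \gamma}.
\]
Both terms are bounded by a multiple of the left side of \eqref{sum}.
\end{proof}

\section{Effective Strict Convexity of the Surface Tension}
\label{Convexity}

In this section we prove Theorem \ref{modulus}. We use the notation of Section \ref{Swapping}, and fix $\cK$ and $\rho$ as in Section \ref{Reduction}. We first show that two distinct large clusters are unlikely to come close to each other at many places. We then rearrange two surfaces of different slopes into a pair for which they do.

\subsection{A Two-Arm Estimate}

Fix $p \in \cK$, a level $k \in \Z$, and an integer $K$ larger than a suitable constant.

\begin{definition}
\label{twoarm}
An edge is \emph{low} if it is $k$-open and $f < k$ at its ends. An \emph{arm} of a cube $Q$ is a connected component of the graph on $Q$ formed by the low edges that contains a vertex adjacent to $Q^c$. The \emph{core} and \emph{cell} of $y \in \Z^d$ are $y + Q_K$ and $y + Q_{10dK}$. We call $y$ \emph{flat} if there is an affine function of slope $p$ that is within $\rho K$ of both $h$ and $h' + k$ on the cell of $y$. We call $y$ a \emph{two-arm site} of $Q$ if it is flat, its cell lies in $Q$, and its core meets two distinct arms.
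\end{definition}

\begin{lem}
\label{surgery}
If $y$ is flat, then one can modify $h$ and the marks inside of its cell, keeping the weight \eqref{weight} positive, in such a way that the new set of low edges is the union of the old one with a connected set $F$ of edges. The set $F$ lies in the cell and covers the core.
\end{lem}

\begin{proof}
By adding $k$ to $h'$, we may assume that $k = 0$. Let $g, g'$ be height functions with $g < g'$ at both ends of an edge $e = \{ x, x' \}$, and write $V = V_{x' - x}$. For the pair $(g, g')$, the probability that $e$ is low equals $1 - e^{-\Delta}$, where
\[
\Delta = V \big( g(x') - g'(x) \big) + V \big( g'(x') - g(x) \big) - V(\nabla_e g) - V(\nabla_e g').
\]
Call $e$ \emph{linkable} for $(g, g')$ if $g < g'$ on $e$ and $\Delta > 0$. This property persists if $g$ is lowered on $e$. Indeed, if $\Delta$ is infinite it remains so. If it is finite, then it is the sum of the nonnegative terms $V(j - i + 1) + V(j - i - 1) - 2V(j - i)$ over $g(x) \le i < g'(x)$ and $g(x') \le j < g'(x')$.

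Let $\Lambda$ be the affine function from Definition \ref{twoarm}, and define the height function $P(x) = \lfloor \Lambda(x) + \rho (|x - y| - 5dK) \rfloor$. Then $P < h' - 2q$ on the core, and $P \ge h \vee h'$ at the points of the cell with $|x - y| \ge 7dK$. Let $S$ be the component of $y$ in the graph of edges linkable for $(P, h')$. It contains the core and lies within distance $7dK$ of $y$.

Let $\widetilde{P}$ equal $P$ on $S$ and $P \vee h'$ elsewhere. This is a height function, since on an edge leaving $S$ either $\widetilde{P} = P$ or $\Delta = 0$. Replace $h$ by $\widetilde{h} = h \wedge \widetilde{P}$ in the cell. At a vertex outside of $S$, either $h < h'$ and $\widetilde{h} = h$, or both $h$ and $\widetilde{h}$ are at least $h'$. So we may choose the marks on edges disjoint from $S$ in such a way that the same ones are low as before.

Let $F$ be the set of edges meeting $S$ that are linkable for $(\widetilde{h}, h')$, and choose their marks to make them low. Since $\widetilde{h} \le h$, the set $F$ contains all formerly low edges meeting $S$. Since $\widetilde{h} \le P$ on $S$, it connects $S$.
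\end{proof}

The proof of the next lemma adapts the argument of Gandolfi-Grimmett-Russo \cite{GGR} for the theorem of Aizenman-Kesten-Newman \cite{AKN}.

\begin{lem}
\label{expected}
Let $Q$ be a cube of side length $n$. Under any $\P_Q^{\xi} \otimes \P_Q^{\xi'}$, the expected number of two-arm sites of $Q$ is at most $e^{C K^d} n^{d - 1/3}$.
\end{lem}

\begin{proof}
It suffices to count the sites $y$ in one coset of $30dK \Z^d$ whose cells lie in $Q$. The \emph{state} of $y$ consists of the heights in its cell and the marks of the edges meeting it. Condition on everything else. The states are then independent, and each possible value has probability at least $\pi = e^{-C K^d}$. In particular, there are at most $\pi^{-1}$ such values.

For each $y$, sample an independent, uniformly random possible state $\alpha_y$. If it is flat, let $\alpha_y^*$ and $F_y$ be the state and edge set that Lemma \ref{surgery} produces from it. Call $y$ \emph{active} if $\alpha_y$ is flat, $\alpha_y^* \ne \alpha_y$, and the actual state is one of these two. Given the configuration, a two-arm site has $\alpha_y$ equal to its actual state with probability at least $\pi$. It is then active, and $F_y$ meets two arms. So it suffices to show that the expected number of active $y$ for which $F_y$ meets at least two arms is at most $C \pi^{-1} n^{d - 1/3}$.

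Condition further on the $\alpha_y$, on the set of active sites, and on the states of the others. For active $y$, the indicators $\iota_y$ that the state is $\alpha_y^*$ are now independent, with means $p_y \ge \pi$. The low edges form the union of a fixed set with the $F_y$ for which $\iota_y = 1$. Set $Y_y = 1 - \iota_y / p_y$, which is centered and at most $\pi^{-1}$ in absolute value.

For a set $\mathcal{U}$ of vertices, let $N(\mathcal{U})$ be the number of active $y$ such that $F_y$ meets $\mathcal{U}$, and let $\Sigma(\mathcal{U})$ be the sum of $Y_y$ over them. If $F_y$ meets two arms, then $\iota_y = 0$ and $Y_y = 1$. So the number we seek is at most
\[
\sum_{\mathcal{C}} \Sigma(\mathcal{C}) - \Sigma \Big( \bigcup_{\mathcal{C}} \mathcal{C} \Big),
\]
where $\mathcal{C}$ ranges over the arms.

Starting from any fixed set of vertices, we may explore their low components in $Q$, revealing $\iota_y$ when $F_y$ is first reached. The partial sums of the revealed $Y_y$ form a martingale. Starting from all vertices adjacent to $Q^c$ shows that the second term above has mean $0$. Now start from each such vertex separately. By the Azuma-Hoeffding inequality and a union bound over the vertex and the time, outside of an event of probability $C n^{2d} \exp(-n^{1/3} / 2)$ we have $|\Sigma(\mathcal{C})| \le \pi^{-1} n^{1/6} N(\mathcal{C})^{1/2}$ for every arm. There are at most $C n^{d-1}$ arms, and $\sum_{\mathcal{C}} N(\mathcal{C}) \le n^d$ since the cells are disjoint. By the Cauchy-Schwarz inequality, the first term is then at most $C \pi^{-1} n^{d - 1/3}$. On the exceptional event it is at most $\pi^{-1} n^d$, which contributes at most $C \pi^{-1}$ to the mean.
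\end{proof}

\begin{cor}
\label{deviation}
Let $\beta \in (0, 1)$, and let $L$ be large in terms of $\beta$ and $K$. Under any $\P_{Q_L}^{\xi} \otimes \P_{Q_L}^{\xi'}$, the probability that $Q_L$ has at least $\beta |Q_L|$ two-arm sites is at most $\exp \big( - \beta^C e^{-C K^d} |Q_L| \big)$.
\end{cor}

\begin{proof}
Pack $Q_L$ with cubes of side length $n = \lceil \beta^{-3} e^{C' K^d} \rceil$, separated by walls of width $\fr$, for a large constant $C'$. For all but $\beta |Q_L| / 4$ of the sites of $Q_L$, the cell lies in one of these cubes. A two-arm site of $Q_L$ of this kind is a two-arm site of that cube. Given the heights outside of the cubes, the proportions of two-arm sites in them are independent. Their means are at most $\beta / 4$ by Lemma \ref{expected}. Hoeffding's inequality gives the bound $\exp(-c \beta^2 n^{-d} |Q_L|)$.
\end{proof}

A \emph{Gibbs pair} is a random marked pair whose conditional law in each finite $R$ is \eqref{weight}, given the \emph{exterior data}. These consist of the heights outside of $R$ and the marks of the edges not meeting $R$. The additive constants in $h$ and $h'$ may be fixed by any rule that depends only on the exterior data. A \emph{rearrangement} in $Q_L$ is, for each value of the exterior data, an injective map $(\zeta, f, m) \mapsto (\zeta, \widehat{f}, m)$ of marked pairs, such that $\widehat{f}$ is determined outside of $Q_L$ by the exterior data.

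\begin{cor}
\label{transfer}
Consider a Gibbs pair with marginals in $\fG_p$ and $\fG_{p'}$, where $p, p' \in \cK$, and set $\overline{p} = (p + p') / 2$. Suppose we are given rearrangements in the $Q_L$ such that $\max_{\partial Q_L} |\widehat{f}| = o(L)$ almost surely. Suppose also that, with probability bounded away from $0$, the rearranged pair has at least $\beta |Q_L|$ two-arm sites for the parameters $(\overline{p}, k, K)$. Then
\[
\sigma(p) + \sigma(p') - 2 \sigma(\overline{p}) \ge \beta^C e^{-C K^d}.
\]
\end{cor}

\begin{proof}
Let $(\xi, \xi')$ and $(\widehat{\xi}, \widehat{\xi}')$ be the original and rearranged heights outside of $Q_L$. By \eqref{weight}, injectivity, and Corollary \ref{deviation}, the conditional probability of the event in question is at most
\[
\exp \big( \cE_{Q_L}(\xi) + \cE_{Q_L}(\xi') - \cE_{Q_L}(\widehat{\xi}) - \cE_{Q_L}(\widehat{\xi}') - \beta^C e^{-C K^d} |Q_L| \big).
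\]
On $\partial Q_L$, the functions $\widehat{\xi}$ and $\widehat{\xi}'$ equal $(\zeta \pm \widehat{f}) / 2$, so they are within $o(L)$ of a plane of slope $\overline{p}$. If the claimed inequality failed, Lemma \ref{tension} would imply that this conditional probability tends to $0$ almost surely. That is a contradiction.
\end{proof}

\subsection{Folding}

We now define a rearrangement in $Q_L$ that folds the large-scale variation of $f$ into a bounded interval. Set $M = 16q$. For $j \in \Z$, let $D_j$ consist of the vertices outside of $Q_L$ at which $f \le jM$, together with all vertices joined to them by $jM$-open edges that meet $Q_L$. Then $f \le jM$ on $D_j$, and $D_j \subseteq D_{j+1}$. An edge leaving $D_j$ is $jM$-closed, so $|f - jM| \le 2q$ at both of its ends. In particular, each edge leaves at most one $D_j$. Define the \emph{fold} of $f$ by setting, on $D_{j+1} \setminus D_j$,
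\[
\widehat{f} = f - jM \quad \text{if $j$ is even}; \qquad \widehat{f} = (j + 1) M - f \quad \text{if $j$ is odd}.
\]

\begin{lem}
\label{fold}
Folding is a rearrangement, and $0 \le \widehat{f} \le M$ outside of $Q_L$. For odd $j$, the edges leaving $D_j$ are $M$-closed for $\widehat{f}$.
\end{lem}

\begin{proof}
The function $\widehat{f}$ has the parity of $f$, and outside of $Q_L$ it equals $\dist(f, 2M \Z)$. On an edge that leaves no $D_j$, we have $|\nabla_e \widehat{f}| = |\nabla_e f|$. At the ends of an edge leaving $D_j$, the quantity $|f - jM|$ equals $|\widehat{f}|$ if $j$ is even and $|\widehat{f} - M|$ if $j$ is odd. Since such an edge is $jM$-closed, this gives $|\nabla_e \widehat{f}| \le m_e$ and the last claim.

To prove injectivity, we recover $D_j$ and $f|_{D_j}$ from the folded pair and the exterior data, by induction on $j$. For $j$ sufficiently negative, $D_j$ is disjoint from $Q_L$. Given $D_j$ and $f|_{D_j}$, define $\widetilde{f}$ to equal $f$ on $D_j$, and elsewhere to be the result of inverting the $j$-th formula for $\widehat{f}$. Then $\widetilde{f} = f$ on $D_{j+1}$, and $\widetilde{f} = 2(j + 1)M - f$ on $\partial D_{j+1}$. So an edge meeting $D_{j+1}$ is $(j + 1)M$-open for $f$ if and only if it is for $\widetilde{f}$. Exploring from the outside of $Q_L$ thus determines $D_{j+1}$, and $f$ on it.
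\end{proof}

Let $J(x)$ be the least $j$ such that every path from $x$ to $Q_L^c$ meets $D_j$. Outside of $Q_L$ we have $J = \lceil f / M \rceil$. If $x \sim x'$ and $J(x) \le j < J(x')$, then $x \in D_j$ and $x' \notin D_j$. It follows that $|J(x) - J(x')| \le 1$ whenever $x \sim x'$.

\begin{lem}
\label{steep}
Suppose that the cell of $y$ lies in $Q_L$, and that both $h(x) - \overline{p} \cdot x$ and $h'(x) - \overline{p} \cdot x$ have oscillation at most $\rho K / 10$ on it. If the oscillation of $J$ on the core of $y$ is at least $4$, then $y$ is a two-arm site of the folded pair, for the parameters $(\overline{p}, M, K)$.
\end{lem}

\begin{proof}
The cell contains an edge leaving some $D_i$. If it contains a point $x \in D_{j+1} \setminus D_j$, then it also contains an edge leaving $D_j$ (if $i \le j$) or $D_{j+1}$ (if $i > j$). Hence $|\widehat{f}(x)| \le \rho K / 5 + 2M$. Since the folded heights are $(\zeta \pm \widehat{f}) / 2$ and $K$ is large, $y$ is flat.

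Next, let $x \sim x'$ be points of the core with $J(x) \le j < J(x')$. Let $\Gamma$ be the connected component of $\{ |f - jM| \le 4q \}$ containing them. We claim that $\Gamma \not\subseteq Q_L$. Otherwise, let $\Gamma'$ be the set of vertices in $\partial \Gamma$ that can be joined to infinity while avoiding $\Gamma$. Every path from $\Gamma$ to $Q_L^c$ meets $\Gamma'$. Since the cycle space of our graph is generated by triangles, $\Gamma'$ is connected, by Lemma 2 of \cite{T}. As $|f - jM| > 4q$ on $\Gamma'$, the edges within it are $jM$-open, and $f - jM$ has constant sign on it. Now $x$ is joined to $Q_L^c$ inside of $D_j$, so $\Gamma'$ meets $D_j$, and therefore $\Gamma' \subseteq D_j$. This contradicts $J(x') > j$.

So there is a path in $\Gamma \cap Q_L$ from $x$ to a vertex adjacent to $Q_L^c$. Its edges are $(j + 1)M$-open, and so it lies in $D_{j+1} \setminus D_{j-1}$. If $j$ is even, then $|\widehat{f}| \le 4q$ along this path, so it belongs to an arm of the folded pair. By assumption this applies to two even indices $j$ and $j + 2$. The first path lies in $D_{j+1}$ and the second outside of it. By Lemma \ref{fold}, their arms are distinct.
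\end{proof}

\subsection{Proof of Theorem \ref{modulus}}

\begin{proof}[Proof of Theorem \ref{modulus}]
By convexity, moving $p$ and $p'$ symmetrically toward $\overline{p}$ does not increase $\sigma(p) + \sigma(p')$. So we may assume that $b = |p - p'|$ is small. Set $K = \lceil 16 \sqrt{d} M / b \rceil$, and choose a coordinate $i$ with $|p_i - p_i'| \ge b / \sqrt{d}$. Let $h$ and $h'$ be independent samples from the measures of slopes $p$ and $p'$ given by Lemma \ref{concentration}. Mark this pair and fold it in $Q_L$.

Within distance $K$ of $\partial Q_L$ we have $J = f / M + O(K)$. By telescoping, almost surely
\[
\liminf_{L \to \infty} |Q_L|^{-1} \sum_{y \in Q_L} \big| J(y + K \mathbf{e}_i) - J(y) \big| \ge \frac{K |p_i - p_i'|}{M} \ge 16.
\]
Each summand is at most $K$. So for large $L$, the oscillation of $J$ is at least $4$ on the cores of a proportion at least $12 / K$ of the sites in $Q_L$.

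Since $bK \le C$, Lemma \ref{concentration} shows that the oscillation bounds on $h$ and $h'$ in Lemma \ref{steep} fail at any given site with probability at most $C K^d e^{-cK} \le 1 / K$. By Markov's inequality, with probability at least $1/2$ they fail at a proportion at most $2 / K$ of the sites. Hence, by Lemmas \ref{fold} and \ref{steep}, Corollary \ref{transfer} applies with $\beta = 1 / K$. Since $K \le C / b$, the theorem follows.
\end{proof}

\appendix

\section{Proof of Proposition \ref{uniqueness}}
\label{Unique}

Here we follow the approach in Chapter 8 of \cite{S}, which treats nearest-neighbor interactions. Corollary \ref{transfer} takes the place of the Burton-Keane argument used there.

\begin{proof}[Proof of Proposition \ref{uniqueness}]
The set $\fG_s$ is nonempty by Lemma \ref{concentration}. Suppose that it contains two distinct ergodic measures $\mu$ and $\mu'$. Choose an event $\mathcal{O}$, determined by the increments in some $Q_n$, with $\mu[\mathcal{O}] > \mu'[\mathcal{O}]$. Consider any ergodic Gibbs pair with marginals $\mu$ and $\mu'$. One exists, since almost every ergodic component of $\mu \otimes \mu'$, with marks attached, is of this kind.

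Let $I^+$ be the set of levels $k$ for which there is an infinite $k$-cluster with $f > k$, and define $I^-$ likewise with $f < k$. Then $I^+$ is closed downward and $I^-$ is closed upward. Neither is affected by changes in a finite set. By ergodicity, each is almost surely empty, almost surely $\Z$, or almost surely a half-line.

\emph{Step 1: Neither set is empty.} Suppose that $I^+$ is empty; the other case is symmetric. Let $T = 2q(n + 2)$ and $k = f(0) - T$. The $k$-cluster of $0$ is finite and contains $Q_n$. Reflecting it is injective, since $k$ equals $T$ plus the new value of $f(0)$. On the event that the cluster lies in $Q_L$, this map preserves conditional probabilities in $Q_L$ and exchanges the increments of $h$ and $h'$ in $Q_n$. Letting $L$ tend to $\infty$ gives $\mu[\mathcal{O}] \le \mu'[\mathcal{O}]$, a contradiction.

\emph{Step 2: Neither set is $\Z$.} Otherwise, almost surely there is a level $k \in I^-$ with $k + 4M \in I^+$. If a core in $Q_L$ meets two corresponding infinite clusters, then $J \le \lceil k / M \rceil$ at one of its points and $J \ge \lceil k / M \rceil + 4$ at another. So, for large $K$, each site whose cell lies in $Q_L$ satisfies the assumptions of Lemma \ref{steep} with probability at least $3/4$. Corollary \ref{transfer}, with $p = p' = s$ and $\beta = 1/4$, gives a contradiction.

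\emph{Step 3: The sets are disjoint.} By the first two steps we may fix the additive constant in $f$ by requiring that $\max I^+ = 0$. This makes $f$ a stationary field. Suppose that $0 \in I^-$. Replace $f$ by $-f$ at the vertices outside of $Q_L$ where $f > 0$, and at those joined to them by $0$-open edges. This preserves the set of $0$-open edges, so it is a rearrangement, and it satisfies $|\widehat{f}| = |f|$. A core that meets infinite $0$-clusters of both signs meets two distinct arms afterward. For large $K$, each site whose cell lies in $Q_L$ is therefore a two-arm site for $(s, 0, K)$ with probability at least $3/4$. This again contradicts Corollary \ref{transfer}.

\emph{Step 4: Conclusion.} We now know that $f \ge 1$ on every infinite $0$-cluster, and that $f \le 0$ on every infinite $1$-cluster. Let $\pi$ be the probability that the $0$-cluster of the origin is infinite. Reflecting all $0$-clusters that meet $Q_n$, when they are finite, shows that
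\begin{equation}
\label{difference}
\mu[\mathcal{O}] - \mu'[\mathcal{O}] \le |Q_n| \pi.
\end{equation}
Let $\psi_T$ denote truncation to $[-T, T]$. By reflection, finite $0$-clusters contribute nothing to $\E[\psi_T(f(0))]$. So this expectation increases with $T$ to a limit $\theta \ge \pi$. Similarly $\E[\psi_T(f(0) - 1)] \le 0$, and hence $\theta \le 1$.

For any $z \in \Z^d$, the pair $(h, h'(\cdot + z))$, with new marks, is also an ergodic Gibbs pair with marginals $\mu$ and $\mu'$. All of the above applies to it; let $f_z$ and $\theta_z \in [0, 1]$ be the associated field and limit. We have $f_z(x) = f(x) + h'(x) - h'(x + z) + c_z$, where the integer $c_z$ is translation-invariant and so deterministic. Dominated convergence gives $\theta_z = \theta - s \cdot z + c_z$. Since $s \notin \mathbb{Q}^d$, the numbers $s \cdot z$ are dense modulo $1$, and therefore $\inf_z \theta_z = 0$. But \eqref{difference} gives $0 < \mu[\mathcal{O}] - \mu'[\mathcal{O}] \le |Q_n| \theta_z$ for every $z$, which is a contradiction.
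\end{proof}

\end{document}
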